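\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\size}{\mathrm{size}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\ACz}{\mathrm{AC}^0}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gJ}{\mathcal{J}}
\newcommand{\gR}{\mathcal{R}}
\newcommand{\gL}{\mathcal{L}}

\title{Optimal Size-Depth Tradeoffs for\\ Formulas and Star-Free Languages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Every regular language, and every De Morgan formula with $n$ leaves, has depth-$d$ circuits of size $2^{O(n^{1/(d-1)})}$. Parity shows that the exponent $1/(d-1)$ is optimal for regular languages. For formulas and for star-free languages, the known lower bounds reach only about half of this exponent when $d$ is large. We close the gap with a new switching lemma, and we complement the result with a new circuit construction:
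\begin{itemize}
\item For every $d\ge 2$ there are monotone read-once formulas that need depth-$d$ circuits of size $2^{n^{1/(d-1)-o(1)}}$. So the exponent in the 1984 depth reduction of Klawe, Paul, Pippenger, and Yannakakis is optimal also for circuits with negations.
\item The exponents of star-free languages come arbitrarily close to $1/(d-1)$. For fixed $d\ge4$, the Dyck language of height $k$, which is the classical witness for dot-depth $k$, has exponent $1/(d-1)-\Theta(1/k)$.
\item For every $d\ge 4$, a regular language has an exponent below $1/(d-1)$ if and only if it is quasi-aperiodic. Formulas of any fixed depth also have a smaller exponent.
\end{itemize}
\end{abstract}

\section*{Introduction}

The dot-depth of a star-free language is the number of quantifier alternations needed to define it \cite{Tho82}. Quantifier blocks correspond to layers of circuits with unbounded fan-in, and this correspondence is a main reason for the interest of complexity theory in the dot-depth hierarchy. Membership algorithms, such as those of Gla{\ss}er, Schmitz, and Selivanov \cite{GSS08}, tell us whether a given number of alternations suffices. Here we study the quantitative side of the question: {\em what does it cost to use fewer alternations than a language needs?}

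Outside first-order logic the answer is classical. Every regular language has depth-$d$ circuits of size $2^{O(n^{1/(d-1)})}$, and H{\aa}stad \cite{Has89} proved that parity needs this size. There is a parallel upper bound for formulas. Klawe, Paul, Pippenger, and Yannakakis \cite{KPPY84} converted every formula with $n$ leaves into a depth-$d$ circuit of size $2^{O(n^{1/(d-1)})}$, and they showed that this is optimal for {\em monotone} circuits.

Once negations are allowed, the picture has been incomplete. A formula of size $n$ can compute the parity of only about $\sqrt n$ bits, which gives the exponent $1/(2d-2)$. A star-free language cannot compute parity at all. The depth hierarchy theorem \cite{Has89} applies to both, but its exponent is again about $1/(2d)$. The missing factor two is related to the quadratic shrinkage of formulas under the usual random restrictions and projections \cite{FMT23}. We show that the correct exponent is nevertheless that of parity.

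\medskip
{\bf Definitions. }
A {\em circuit} consists of AND and OR gates of unbounded fan-in, and its inputs are literals. Its size is the number of gates. A {\em formula} is a circuit that is a tree, and the size of a formula is its number of leaves. A formula is {\em read-once} if no variable occurs twice. For words of length $n$, the variables are the predicates $Q_a(i)$, which say that position $i$ carries the letter $a$. Let $\size_d(L,n)$ be the least size of a circuit of depth at most $d$ that decides $L$ on words of length $n$. The {\em depth-$d$ exponent} of $L$ is
$$e_d(L)=\inf\{\gamma\ge 0 \mid \size_d(L,n)\le 2^{O(n^\gamma)}\}.$$
The exponent of a class of formulas is defined in the same way, using the worst case over its formulas with at most $n$ leaves. The {\em Dyck languages of bounded height} are $D_0=\{\varepsilon\}$ and $D_{k+1}=(aD_kb)^*$. They are star-free, and they witness that the dot-depth hierarchy is infinite \cite{BK78}. The {\em quasi-aperiodic} languages are those definable in first-order logic with order and modular predicates. They are exactly the regular languages in $\ACz$ \cite{BCST92}.

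\medskip
{\bf Our Contribution. }
We prove a lower bound and an upper bound.
\begin{enumerate}
\item Read-once formulas have exponent exactly $1/(d-1)$ (Theorem~\ref{thm_formulas}), and $e_d(D_k)$ tends to $1/(d-1)$ as $k$ grows (Theorem~\ref{thm_dyck}). The hard function is obtained by iterating the operation that generates Boolean hierarchies, namely a union of differences. The proof replaces random restrictions by random {\em directed cycles} of assignments.
\item For $d\ge4$, every quasi-aperiodic language has an exponent strictly below $1/(d-1)$ (Theorem~\ref{thm_upper}). The saving is inversely proportional to the $\gJ$-depth of an associated monoid. For $D_k$ this matches the first result up to a factor that depends only on $d$ (Theorem~\ref{thm_exact}).
\end{enumerate}
Hence circuits of depth four already distinguish the regular languages in $\ACz$ from all others, although there is no gap between the two ranges of exponents. Another consequence is that the two theorems of \cite{KPPY84} behave differently in the presence of negations. Their depth reduction keeps its optimal exponent, while their hierarchy theorem loses its exponent at every depth $d\ge4$ (Corollary~\ref{cor_constdepth}). Table~\ref{tbl} summarizes the results.

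\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|l}
 & depth-$d$ exponent & source\\ \hline\hline
regular, not quasi-aperiodic & $1/(d-1)$ & \cite{Has89,BCST92}\\ \hline
formulas; read-once formulas & $1/(d-1)$ & $\le$ \cite{KPPY84}, $\ge$ Theorem~\ref{thm_formulas}\\ \hline
supremum over star-free languages & $1/(d-1)$ & Theorem~\ref{thm_dyck}\\ \hline
each quasi-aperiodic language, $d\ge4$ & less than $1/(d-1)$ & Theorem~\ref{thm_upper}\\ \hline
formulas of fixed depth, $d\ge4$ & less than $1/(d-1)$ & Corollary~\ref{cor_constdepth}\\ \hline
$D_k$, $d\ge4$ & $1/(d-1)-\Theta(1/k)$ & Theorem~\ref{thm_exact}
\end{tabular}
\caption{Exponents of circuits of fixed depth $d$.}\label{tbl}
\end{table}

\medskip
{\bf Related Work. }
For $d=3$, the optimal exponent for formulas is due to H{\aa}stad, Jukna, and Pudl\'ak \cite{HJP95}. Their top-down method was recently extended to all depths for parity \cite{Kor26}. Restrictions and projections that are adapted to a hard function appear in \cite{Has89,HRST17,FMT23}. A switching argument that removes several levels of a recursive problem at once appears in \cite{Man26}. The notion closest to ours is the hiding projection of Filmus, Meir, and Tal \cite{FMT23}, which corresponds to a cycle of length two. The proof of our switching lemma adapts Razborov's encoding argument \cite{Raz95}.

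Encoding the values of a recursive promise function by the balance of a Dyck word is an idea of Ambainis et al.\ \cite{ABI20}. The algebraic part of our upper bound goes back to Sch\"utzenberger's theorem \cite{Sch65}, which Aaronson, Grier, and Schaeffer \cite{AGS19} turned into a quantum query algorithm for star-free languages. We also use Lautemann's shifts \cite{Lau83} and the list recovery of random codes. The circuit size of regular languages without a depth bound is classified in \cite{GM26}. For the membership problem of the dot-depth hierarchy we refer to \cite{PZ24} and to the recent preprint \cite{DD26}; these results are not used here.

\medskip
{\bf Paper Outline. }
Section~\ref{sec_prelim} collects known facts. Section~\ref{sec_idea} explains the method in the easy case of depth two. In section~\ref{sec_switch} we construct the cycles and prove the switching lemma, and in section~\ref{sec_lower} we derive the lower bounds. Section~\ref{sec_upper} contains the circuit construction. The two directions are combined in section~\ref{sec_exact}.

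\section{Preliminaries}\label{sec_prelim}

Logarithms have base $2$, and $[m]=\{1,\dots,m\}$. For a word $x$ and an interval $I$ of positions, $x_I$ is the factor of $x$ at $I$. All circuits are nonuniform.

\subsection{Circuits and Protocols}

A DNF (resp., CNF) has {\em width} $w$ if each term (resp., clause) has at most $w$ literals. A function with a decision tree of depth $w$ has both a DNF and a CNF of width $w$. The {\em height} of a gate is the largest number of gates on a path from an input to this gate.

We describe circuits by the following standard game \cite{KPPY84,KW90}. One player holds a word of length $n$ in $L$, and the other holds a word of length $n$ outside $L$. They send messages alternately. At the end, the transcript must determine a position where the words differ, together with the two letters at this position.

\begin{proposition}[\cite{KPPY84,KW90}]\label{prop_kw}
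A deterministic protocol for this game with $d$ messages of at most $b$ bits each implies $\size_d(L,n)\le 2^{O(db)}$. The top gate is an OR if the holder of the word in $L$ speaks first, and an AND otherwise.
\end{proposition}

\subsection{Preliminaries on Regular Languages}

For elements of a finite monoid $M$ we write $s\le_\gJ s'$, $s\le_\gR s'$, and $s\le_\gL s'$ if $s$ belongs to $Ms'M$, $s'M$, and $Ms'$, respectively. The associated equivalences are $\gJ$, $\gR$, and $\gL$. We need two facts \cite{Pin86}. First, if $s\le_\gR s'$ and $s\,\gJ\,s'$, then $s\,\gR\,s'$, and the same holds for $\gL$. Second, if $M$ is {\em aperiodic} (contains no nontrivial group), then elements that are both $\gR$- and $\gL$-equivalent are equal. The {\em $\gJ$-depth} of $M$ is the largest number of elements in a strict $\le_\gJ$-chain. A language is star-free if and only if it is first-order definable, and if and only if it is recognized by a finite aperiodic monoid \cite{Sch65,MP71}.

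A regular language $L\subseteq A^*$ with syntactic morphism $\eta$ is quasi-aperiodic if and only if no set $\eta(A^\ell)$ contains a nontrivial group \cite{BCST92}. In this case, choose $\ell\ge1$ with $\eta(A^\ell)=\eta(A^{2\ell})$. Then $\eta((A^\ell)^*)=\eta(A^\ell)\cup\{1\}$ is an aperiodic monoid.

The next statement is well known. We recall the proof because we will reuse its protocol.

\begin{proposition}\label{prop_classical}
Let $L$ be regular and $d\ge2$. Then $e_d(L)\le 1/(d-1)$. Equality holds if $L$ is not quasi-aperiodic.
\end{proposition}

\begin{proof}
In a {\em splitting round}, the speaker names an interval on which the two words have different images under $\eta$. He cuts it into $T$ parts of nearly equal length and sends his images of these parts. The other player then knows a part on which the images differ. For $T=\lceil n^{1/(d-1)}\rceil$ the parts in round $d-1$ have at most one letter, so the letters themselves can be sent. Round $d$ names a differing position.

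Now let $\eta(A^\ell)$ contain a nontrivial group. Choose $u_0,u_1\in A^\ell$ that are mapped to its identity and to some other element $g$. For suitable words $v,v'$, membership of $v u_{x_1}\cdots u_{x_n}v'$ in $L$ is a nonconstant function of $x_1+\dots+x_n$ modulo the order of $g$. This function of $x\in\{0,1\}^n$ has average sensitivity $\Omega(n)$. Circuits of size $S$ and depth $d$ have average sensitivity $O(\log S)^{d-1}$ \cite{Bop97}.
\end{proof}

\section{Tours and Circuits of Depth Two}\label{sec_idea}

A lower bound by random restrictions hides a small change of the input, so that a narrow term does not notice it. Usually this change is hidden in both directions. We only ask that it is hidden in one direction, and we return to the starting point along a different path.

\begin{definition}
A {\em tour} of length $r\ge2$ on a set $V$ of variables is a random sequence $(z_s)_{s\in\Z_r}$ of assignments in $\{0,1\}^V$. {\em Step $s$} leads from $z_s$ to $z_{s+1}$. It is {\em $p$-spread} if
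$$\Pr[\,z_{s+1}(i)\ne z_s(i)\mid z_s=x\,]\le p$$
for all $i\in V$ and all $x$ in the support of $z_s$. The tour is $p$-spread if all its steps are. It is a tour {\em for} a function $f$ if always $f(z_0)=0$ and $f(z_1)=1$.
\end{definition}

\begin{lemma}\label{lem_two}
Let $(z_s)$ be a $p$-spread tour of length $r$ for $f$. If $f$ has a DNF or a CNF of width $w$, then $wrp\ge1$.
\end{lemma}

\begin{proof}
Let $g\in\{f,\neg f\}$ have a DNF of width $w$. If $g(z_s)=1$, consider the first term satisfied by $z_s$. Step $s$ changes one of its variables with probability at most $wp$. So the probability that some step takes $g$ from $1$ to $0$ is at most $wrp$. Such a step always exists, since $g$ is not constant on the cycle.
\end{proof}

A tour of length two is a hiding projection to one variable in the sense of \cite{FMT23}. By the shrinkage theorem proved there, a function with such a tour needs formulas of size $p^{-2+o(1)}$. With longer tours we will get down to size $p^{-1-o(1)}$.

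The construction starts from the function $\bigvee_j (x_j\wedge\neg x'_j)$. Suppose that half of the pairs $(x_j,x'_j)$ have the value $00$ and the others have the value $11$. We let a random pair move along the triangle
$$00\;\longrightarrow\;10\;\longrightarrow\;11\;\longrightarrow\;00 .$$
Before the first and the third step, this pair is hidden among many equal pairs. Before the second step it is visible, but this step changes a variable from $0$ to $1$. If the variable is itself a copy of the function, then this change is a {\em first} step of the copy, and so it is hidden again. When we iterate the function, every step is therefore hidden on all levels but one.

\section{A New Switching Lemma}\label{sec_switch}

\subsection{Tours for Iterated Differences}

A {\em difference tree} of height $0$ is a variable. A difference tree of height $h+1$ is a formula
\begin{equation}\label{eq_diff}
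\bigvee_{j}\,(F_j\wedge\neg F'_j),
\end{equation}
where the {\em children} $F_j,F'_j$ are difference trees of height $h$ on pairwise disjoint sets of variables. Under an assignment, the {\em type} of the pair $(F_j,F'_j)$ is its pair of values. The assignment is {\em legal} if in every subtree of the form (\ref{eq_diff}), no pair has type $01$ and at most one pair has type $10$.

Let $G_{h,m}$ be the difference tree of height $h$ in which every disjunction has $2m$ pairs. It has $(4m)^h$ variables.

\begin{lemma}\label{lem_tour}
For all $h\ge0$ and $m\ge1$ there is an $m^{1-h}$-spread tour of length $2^h+1$ for $G_{h,m}$ that consists of legal assignments.
\end{lemma}

\begin{proof}
We first define distributions $\mu_h^0$ and $\mu_h^1$ on legal assignments with the values $0$ and $1$, respectively. For $h=0$ there is no choice. For $\mu_{h+1}^0$, arrange $m$ types $00$ and $m$ types $11$ in uniformly random order. For $\mu_{h+1}^1$, arrange $m-1$ types $00$, $m$ types $11$, and one type $10$ in uniformly random order. In both cases, draw each child independently from $\mu_h^0$ or $\mu_h^1$, as its prescribed value demands.

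By induction on $h$ we construct a tour of length $2^h+1$ with these properties:
\begin{enumerate}
\item[(1)] $z_1$ has distribution $\mu_h^1$, and every other $z_s$ has distribution $\mu_h^0$;
\item[(2)] step $0$ is $m^{-h}$-spread;
\item[(3)] every step is $m^{1-h}$-spread.
\end{enumerate}
For $h=0$ take $z_0=0$ and $z_1=1$.

Assume that such a tour of length $r$ is given for height $h$. Label the $2m$ pairs of $G_{h+1,m}$ uniformly at random with one label $P$, one label $Q$, $m-1$ labels $00$, and $m-1$ labels $11$. The children of the pairs labeled $00$ and $11$ are drawn independently from $\mu_h^0$ and $\mu_h^1$, and they never move. The four children of $P$ and $Q$ receive independent copies of the given tour. Write $(s_1,s_2;s_3,s_4)$ for the assignment in which the children of $P$ are at the indices $s_1,s_2$ of their tours and those of $Q$ are at $s_3,s_4$. The new tour consists of the following assignments, in this order:
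\begin{align*}
&(0,0;1,1),\qquad (1,0;1,1),\\
&(1,1;s,s)\quad\text{for } s=2,\dots,r,\\
&(s,s;1,1)\quad\text{for } s=2,\dots,r-1 .
\end{align*}
Recall that index $r$ equals index $0$. The length is $2r-1=2^{h+1}+1$. In each step, including the one that closes the cycle, every child either stays or makes one step of its own tour.

In $z_1=(1,0;1,1)$, the pair $P$ has type $10$ and $Q$ has type $11$. In every other assignment one of them has type $00$ and the other has type $11$. Given the labels, the children are independent, and the distribution of a child at a fixed index depends only on its value. This proves (1). It also shows the following: if $P$ or $Q$ has type $00$ or $11$ in $z_s$, then given $z_s$ it is uniformly distributed among the $m$ pairs of this type.

Given the labels and $z_s$, the next step of a child obeys the bounds (2) and (3) for height $h$, because the children are independent. Fix a variable. For $s\neq1$, its pair is one of $P,Q$ with conditional probability $1/m$. So step $s$ changes the variable with probability at most $m^{-1}m^{1-h}=m^{-h}$. In step $0$ the only moving child makes its own step $0$, which gives the better bound $m^{-1}m^{-h}$.

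It remains to consider step $1$, where $P$ is known. The only moving child of $P$ makes its own step $0$, so a variable of $P$ changes with probability at most $m^{-h}$. Any other variable belongs to $Q$ with probability at most $1/m$, so it changes with probability at most $m^{-1}m^{1-h}=m^{-h}$. This proves (2) and (3) for height $h+1$.
\end{proof}

\subsection{Switching along Tours}

Let the variables of a function $f$ be partitioned into blocks $V_1,\dots,V_N$, and let $z=(z^1,\dots,z^N)$ consist of one tour on each block. We replace each block by a single new variable and obtain the function
$$f_z(y_1,\dots,y_N)=f(z^1_{y_1},\dots,z^N_{y_N}),\qquad y\in\{0,1\}^N .$$
This substitution maps every old variable to a constant or to a literal. Only the first two assignments of each tour occur in $f_z$. The others are needed for the analysis.

\begin{theorem}\label{thm_switch}
Let $f$ have a DNF or a CNF of width $w$. Let $z^1,\dots,z^N$ be independent $p$-spread tours of length $r$, where $8wrp\le1$. Then for every $t\ge0$, the probability that $f_z$ has no decision tree of depth $t$ is at most $2^{-t}$.
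\end{theorem}

\begin{proof}
By negating $f$ we may assume that it is a DNF. Fix an order of the terms and of the literals in each term. For a term $C$ and a block $b$, let $S_b(C)$ be the set of all $s\in\Z_r$ such that $z^b_s$ satisfies all literals of $C$ from $V_b$.

{\em The decision tree.} Fix $z$. The tree works in stages. Call a term $C$ {\em possible} if $y_b\in S_b(C)$ for all blocks $b$ that have been queried, and $S_b(C)\ne\emptyset$ for all other blocks. If no term is possible, the tree outputs $0$. Otherwise, let $C$ be the first possible term. If $S_b(C)=\Z_r$ for all unqueried blocks, the tree outputs $1$. If not, it queries $y_b$ for all unqueried blocks with $S_b(C)\ne\Z_r$, and it starts the next stage. This tree computes $f_z$.

{\em Encoding a path.} For $q\ge1$, let $E_q$ be the event that the tree makes exactly $q$ queries on some input. For each $z\in E_q$ fix such an input $y$. Suppose that block $b$ is queried in a stage with term $C$. Then $S_b(C)$ is a nonempty proper subset of $\Z_r$. So there is an index $e_b\in S_b(C)$ with $e_b+1\notin S_b(C)$, and step $e_b$ of $z^b$ changes some variable of $C$. For each query, write down the position of such a variable in $C$, the answer $y_b$, and whether the query is the last one of its stage. We call the resulting sequence the {\em record} of $z$. There are at most $(4w)^q$ possible records.

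{\em Decoding.} Choose $\sigma_1,\dots,\sigma_N\in\Z_r$ uniformly at random, independently of each other and of $z$. For a fixed record, consider the following test. It starts with the assignment $x=(z^1_{\sigma_1},\dots,z^N_{\sigma_N})$, and initially no block is open. For each stage of the record, it selects the first term that is satisfied by the current $x$. For each entry of this stage, it takes the variable $i$ at the recorded position of the selected term. Let $b$ be the block of $i$. The test checks that $b$ is not open and that step $\sigma_b$ of $z^b$ changes $i$. It then opens $b$ and replaces block $b$ of $x$ by $z^b_{y_b}$, using the recorded answer. The test {\em succeeds} if all required terms and positions exist and all $q$ checks are passed.

For each fixed record, the test succeeds with probability at most $p^q$. Indeed, the next variable to be checked is determined by $\sigma$, the initial assignment, and the tours of the open blocks. Given these data, the tour of an unopened block $b$ is conditioned only on $z^b_{\sigma_b}$. So each check is passed with conditional probability at most $p$.

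On the other hand, let $z\in E_q$, and assume that $\sigma_b=e_b$ for all $q$ queried blocks. Given $z$, this happens with probability $r^{-q}$. We claim that the test succeeds on the record of $z$. Assume that it has followed the tree up to a stage with term $C$. Then the blocks queried earlier are at their indices $y_b$, and the other blocks are at their indices $\sigma_b$. The terms before $C$ are not possible, so $x$ falsifies them. The term $C$ is satisfied: we have $y_b\in S_b(C)$ for the blocks queried earlier, $\sigma_b=e_b\in S_b(C)$ for the blocks of this stage, and $S_b(C)=\Z_r$ for all others. Hence the test selects $C$, and its checks are passed by the choice of the $e_b$. This proves the claim.

Comparing the two bounds gives $\Pr[E_q]\,r^{-q}\le(4w)^qp^q$. So $\Pr[E_q]\le2^{-q}$, and the theorem follows by summing over $q>t$.
\end{proof}

\section{Lower Bounds for Formulas and Star-Free Languages}\label{sec_lower}

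For $d,h\ge2$ and $m\ge1$, let $F_{d,h,m}$ be the following difference tree. It has $d-1$ layers of copies of $G_{h,m}$, and below these one layer of copies of $G_{2,40}$. Each variable of a layer is replaced by a new copy from the next layer. So $F_{d,h,m}$ has height $h(d-1)+2$ and $25600\cdot(4m)^{h(d-1)}$ variables.

\begin{theorem}\label{thm_core}
Let $t=\lfloor m^{h-1}/(8(2^h+1))\rfloor$ and assume $t\ge1$. Every depth-$d$ circuit that agrees with $F_{d,h,m}$ on all legal assignments has at least $2^t$ gates.
\end{theorem}

\begin{proof}
Assume that there is such a circuit with fewer than $2^t$ gates. We remove $d-1$ layers of $F_{d,h,m}$, from the bottom upwards. To remove a layer, we take its copies as blocks and apply the substitution of Theorem~\ref{thm_switch} with the tours of Lemma~\ref{lem_tour}. The assignment $z^b_{y_b}$ is legal and gives block $b$ the value $y_b$. Therefore the resulting circuit agrees with the remaining tree on all legal assignments.

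We show that the substitutions can be chosen such that after $j$ of them, every gate of height at most $j$ has a decision tree of depth $t$. A gate of height one is a DNF or a CNF of width one. The tours for $G_{2,40}$ have $r=5$ and $p=1/40$, so Theorem~\ref{thm_switch} and a union bound settle the case $j=1$. Suppose that the claim holds for $j$. Then every gate of height at most $j+1$ has a DNF or a CNF of width $t$. The tours for $G_{h,m}$ satisfy $8trp\le1$, so the same argument gives the claim for $j+1$.

After $d-1$ substitutions a single copy of $G_{h,m}$ remains, and the output gate has a DNF or a CNF of width $t$. The tour of Lemma~\ref{lem_tour} is a tour for the function computed at this gate. Since $trp\le1/8$, this contradicts Lemma~\ref{lem_two}.
\end{proof}

\begin{theorem}\label{thm_formulas}
There is a constant $c_0$ with the following property. For all $d\ge2$ and $n$ with $u=n^{1/(d-1)}\ge c_0$, there is a monotone read-once formula with at most $n$ variables whose depth-$d$ circuits have size at least
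$$2^{\,u\cdot 2^{-c_0\sqrt{\log u}}}.$$
For fixed $d$ this bound is $2^{n^{1/(d-1)-o(1)}}$.
\end{theorem}

\begin{proof}
Let $v=u/25600$, $h=\lceil\sqrt{\log v}\,\rceil$, and $m=\lfloor v^{1/h}/4\rfloor$. If $c_0$ is large, then $h\ge2$ and $m\ge v^{1/h}/8$. The formula $F_{d,h,m}$ has at most $25600\,v^{d-1}\le n$ variables, and Theorem~\ref{thm_core} applies with
$$t\;\ge\; v^{1-1/h}\,2^{-4h-1}-1\;\ge\;u\cdot2^{-O(\sqrt{\log u})}.$$
Move all negations to the leaves. Every variable occurs once, so renaming the negated variables yields a monotone read-once formula with the same circuit complexity.
\end{proof}

Theorem~\ref{thm_core} only concerns legal assignments, and on these a difference tree can be evaluated by a bounded counter. This transfers the lower bound to the dot-depth hierarchy.

\begin{theorem}\label{thm_dyck}
Fix $d,h\ge2$ and $k\ge4h(d-1)+11$. For even $n$,
$$\size_d(D_k,n)\;\ge\;2^{\Omega(n^{(1-1/h)/(d-1)})}.$$
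\end{theorem}

\begin{proof}
Let $F$ be a difference tree of height $H$ whose variables are $x_1,\dots,x_N$ from left to right. Let $\epsilon_i=1$ if the number of negations above $x_i$ is even, and $\epsilon_i=-1$ otherwise. We claim that every legal $x$ satisfies
\begin{equation}\label{eq_balance}
\sum_{i=1}^N\epsilon_ix_i=F(x)\qquad\text{and}\qquad -H\le\sum_{i=1}^{q}\epsilon_ix_i\le H+1\quad\text{for } 0\le q\le N .
\end{equation}
This is clear for height $0$. Assume it for height $H$, and consider a tree (\ref{eq_diff}) of height $H+1$. A pair contributes $F_j(x)-F'_j(x)$. By legality, this is $1$ for at most one pair and $0$ for the others, which proves the equation. A prefix sum has the form $\gamma+\pi$ or $\gamma+F_j(x)-\pi$, where $\gamma\in\{0,1\}$ comes from the complete pairs and $\pi$ is a prefix sum of a child. Both lie between $-H-1$ and $H+2$. This proves (\ref{eq_balance}).

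Let $w_i=ab$ if $x_i=0$. If $x_i=1$, let $w_i=aa$ for $\epsilon_i=1$ and $w_i=bb$ for $\epsilon_i=-1$. Put
$$w(x)=a^{2H}\,w_1\cdots w_N\,b^{2H}.$$
Let $x$ be legal. By (\ref{eq_balance}), the number of $a$'s minus the number of $b$'s lies between $0$ and $4H+3$ in every prefix of $w(x)$, and it equals $2F(x)$ in the whole word. So for $k\ge4H+3$ we have $w(x)\in D_k$ if and only if $F(x)=0$. This remains true if we append factors $ab$. Each letter depends on at most one variable. Hence a circuit for $D_k$ yields a circuit of the same size and depth that agrees with $F$ on legal assignments.

Now take $F=F_{d,h,m}$, so that $4H+3=4h(d-1)+11$, and choose $m$ maximal with $|w(x)|\le n$. Then $m=\Theta(n^{1/(h(d-1))})$, and Theorem~\ref{thm_core} gives the lower bound $2^{\Omega(m^{h-1})}$.
\end{proof}

\begin{remark}
The theorem has a logical reading. A $\Sigma_j$-sentence with $v$ quantified variables and arbitrary numerical predicates yields circuits of depth $j+1$ and size $2^{O(v\log n)}$. So for $k\ge4hj+11$, such a sentence needs $\Omega(n^{(1-1/h)/j}/\log n)$ variables to define $D_k$ on the words of even length $n$.
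\end{remark}

\section{Smaller Circuits for Quasi-Aperiodic Languages}\label{sec_upper}

We now show that the loss in Theorem~\ref{thm_dyck} cannot be avoided.

\begin{theorem}\label{thm_upper}
Let $L\subseteq A^*$ be recognized by a morphism $\eta$ into a finite monoid. Let $\ell\ge1$ be such that $M=\eta((A^\ell)^*)$ is aperiodic and has $\gJ$-depth at most $\lambda$. Put $c=16\lambda+8$. Then for every fixed $d\ge4$,
$$\size_d(L,n)\;\le\;2^{O(n^{1/(d-1+1/c)}\log n)}.$$
\end{theorem}

The protocol of Proposition~\ref{prop_classical} ends with a list of $T$ consecutive positions. We will use a list that is scattered over a longer interval. Aperiodicity provides properties of intervals that have short witnesses. Counting these properties lets a player select a few of them whose witnesses contain a difference.

Let $B$ be the alphabet $A^\ell$ together with a padding letter. Let $\alpha:B^*\to M$ be the morphism that is induced by $\eta$ and maps the padding letter to $1$. Put $h=2\lambda$, so that $c=8h+8$. Throughout this section, $\tau$ is a sufficiently large integer, and
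$$T=\tau^c,\qquad \Delta=\tau^{6h+5},\qquad \bar n=\tau\,T^{d-1}.$$
We consider words $x,y\in B^{\bar n}$. Hidden constants may depend on $B$, $M$, $\lambda$, and $d$.

\subsection{Tokens}

Cut the positions into {\em regions} of length $\tau T^2$, and cut each region into $T$ {\em pieces} of length $\tau T$. Cut each piece into {\em nodes of level $h$}, which have length $T/\tau$. For $j=h,\dots,1$, cut each node of level $j$ into $\tau^2$ {\em children} of equal length. These are the nodes of level $j-1$. An interval $I$ is {\em differing} if $\alpha(x_I)\ne\alpha(y_I)$.

A {\em token} is a pair $u=(I,s)$, where $I$ is a node of level at least $1$ and $s\in M$. Its {\em weight} is $|I|/\tau^2$. A word $y$ {\em has} this token if $\alpha(y_{I'})=s$ for some child $I'$ of $I$. In this case, the {\em witness} $W_y(u)$ is the union of the first and the last such child. Its size is at most twice the weight of $u$. Two facts are immediate:
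\begin{enumerate}
\item[(a)] If $y$ has $u$ and $x$ does not, then $x$ and $y$ differ at a position of $W_y(u)$.
\item[(b)] If $x$ has $u=(I,s)$ and $y$ does not, then they differ at a position of $I$, and $|I|\le T/\tau$.
\end{enumerate}

\begin{lemma}\label{lem_aperiodic}
Let $P$ be a differing piece. If $x$ and $y$ agree on $W_y(u)$ for all tokens $u$ that $y$ has in $P$, then $x$ has strictly more tokens in $P$ than $y$.
\end{lemma}

\begin{proof}
By (a), $x$ has all tokens of $y$ in $P$. Assume that it has no others. We claim that every differing node $I\subseteq P$ of level at least $1$ has a differing child $I'$ with
$$\alpha(x_I)<_\gJ\alpha(x_{I'})\qquad\text{or}\qquad\alpha(y_I)<_\gJ\alpha(y_{I'}).$$
This gives a contradiction. Indeed, $P$ contains a differing node of level $h=2\lambda$, so we can descend $2\lambda$ times. Neither image decreases in the $\gJ$-order along the way, and each can increase strictly at most $\lambda-1$ times.

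Suppose that the claim fails for $I$. Let $I'$ be its first differing child, and put $s=\alpha(y_{I'})$ and $s'=\alpha(x_{I'})$. Then $s\,\gJ\,\alpha(y_I)$ and $s'\,\gJ\,\alpha(x_I)$. Both words have the tokens $(I,s)$ and $(I,s')$. So $\alpha(x_I)\le_\gJ s$ and $\alpha(y_I)\le_\gJ s'$, and all four elements are $\gJ$-equivalent.

The words agree on the first child on which $y$ has the image $s$, so this child lies before $I'$. Let $\pi$ be the product of the images of the children before $I'$. It is the same for both words, and $\pi\le_\gJ s$. Moreover, $\alpha(x_I)\le_\gR\pi$ and $\alpha(y_I)\le_\gR\pi$. Thus $\pi$ lies in the same $\gJ$-class as the four elements, and therefore $\alpha(x_I)\,\gR\,\pi\,\gR\,\alpha(y_I)$. The symmetric argument with the last differing child gives $\alpha(x_I)\,\gL\,\alpha(y_I)$. By aperiodicity $\alpha(x_I)=\alpha(y_I)$, although $I$ is differing.
\end{proof}

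We identify the tokens of different regions by translation, and we write $U$ for the set of tokens of one region. On each level, the tokens of a piece have total weight $|M|T/\tau$. So
\begin{equation}\label{eq_weights}
\text{the tokens of a piece have weight } h|M|T/\tau,\quad\text{and $U$ has weight } h|M|T^2/\tau .
\end{equation}
A region has $T\tau^{2h}$ nodes of level $1$, and the numbers of nodes on the higher levels decrease geometrically. Hence $|U|\le2|M|T\tau^{2h}\le\tau^{2c}$.

\subsection{Comparing Sets of Tokens}

Let $X,Y\subseteq U$ be the sets of tokens that $x$ and $y$ have in some region, and suppose that $|X|>|Y|$. If the surplus exceeds $\Delta$, sampling finds a token in $X\setminus Y$.

A {\em sample} is a sequence of $T$ elements of $U$. It is {\em accurate} for a word $x$ if, in every region, the fraction of its entries that belong to $X$ differs from $|X|/|U|$ by at most $\Delta/(2|U|)$. If a sample is accurate for both words and $|X|-|Y|>\Delta$, then more of its entries lie in $X$ than in $Y$. So it contains a token of $X\setminus Y$. The next lemma lets the players agree on a few samples, one of which is accurate for both.

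\begin{lemma}\label{lem_samples}
There are samples $R_e$ for $e\in\Z_{\bar n}$ with the following properties, where $k=cd$.
\begin{enumerate}
\item[(1)] For every $y$ there are $s_1,\dots,s_k\in\Z_{\bar n}$ such that for every $e$, at least one of $R_{e+s_1},\dots,R_{e+s_k}$ is accurate for $y$.
\item[(2)] For every $x$ and all $s_1,\dots,s_k\in\Z_{\bar n}$ there is an $e$ such that all of $R_{e+s_1},\dots,R_{e+s_k}$ are accurate for $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $T\cdot(\Delta/(2|U|))^2\ge\tau^2/(16|M|^2)$. By Hoeffding's inequality and a union bound over the regions, a uniformly random sample is inaccurate for a fixed word with probability $\beta\le2^{-\Omega(\tau^2)}$. Choose $\bar n$ samples independently. The probability that more than $\bar n/\tau$ of them are inaccurate for a fixed word is at most $2^{\bar n}\beta^{\bar n/\tau}<|B|^{-\bar n}$. So we can fix the samples such that every word has at most $\bar n/\tau$ inaccurate ones.

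For random $s_1,\dots,s_k$, a fixed $e$ violates (1) with probability at most $\tau^{-k}<1/\bar n$. This proves (1). In (2), at most $k\bar n/\tau<\bar n$ values of $e$ are excluded.
\end{proof}

For a small surplus we use hashing. Let $\nu=12c$, and consider functions $f_1,\dots,f_\nu:U\to[\tau]$. A {\em cell of rank $q$} is given by prescribing the values of $q$ of these functions. It consists of all tokens with these values. There are $O(T)$ cells of rank at most $c$.

\begin{lemma}\label{lem_hash}
The functions $f_i$ can be chosen such that the following holds.
\begin{enumerate}
\item[(1)] Every cell of rank $c-1$ has weight at most $2h|M|T$.
\item[(2)] For all $S_1,\dots,S_\nu\subseteq[\tau]$ of size at most $\tau^{3/4}$, fewer than $\tau$ tokens $u$ satisfy $f_i(u)\in S_i$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose all values independently and uniformly. By (\ref{eq_weights}), a cell of rank $c-1$ has expected weight $h|M|T$. A single token has weight at most $T/\tau^3$. So by the Chernoff bound, the cell violates (1) with probability at most $e^{-\tau^3/3}$. For (2), take a union bound over the sets $S_i$ and over all sets of $\tau$ tokens. The probability of a violation is at most $2^{\nu\tau}|U|^\tau\tau^{-\nu\tau/4}\le(2^\nu\tau^{-c})^\tau$. The total failure probability tends to $0$.
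\end{proof}

Fix such functions for the rest of the section.

\begin{lemma}\label{lem_decode}
Let $X,Y\subseteq U$ with $0<|X|-|Y|\le\Delta$. Suppose that we know $Y$ and the numbers $|X\cap K|$ for all cells $K$ of rank at most $c$. Then we can determine a cell $K$ of rank $c-1$ and a set $\Gamma$ of fewer than $\tau$ tokens such that
$$K\cap(Y\setminus X)\ne\emptyset\qquad\text{or}\qquad\Gamma\cap(X\setminus Y)\ne\emptyset .$$
\end{lemma}

\begin{proof}
We know the {\em excess} $\ex(K)=|X\cap K|-|Y\cap K|$ of every cell of rank at most $c$. If a cell of rank $c$ has negative excess, take a cell $K$ of rank $c-1$ that contains it, and let $\Gamma=\emptyset$. Otherwise all cells of rank at most $c$ have nonnegative excess, since they are disjoint unions of cells of rank $c$.

Write $K[i,v]=\{u\in K\mid f_i(u)=v\}$. Start with the cell $K'=U$, which has positive excess, and repeat the following step. If there is an $i$ such that more than $\tau^{3/4}$ of the sets $K'[i,v]$ have positive excess, replace $K'$ by one of them whose positive excess is minimal. Each step increases the rank by one and divides the excess by more than $\tau^{3/4}$. Since $\Delta\,\tau^{-3(c-1)/4}=\tau^{-1/4}<1$, the process stops before rank $c-1$. For the final $K'$, all sets
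$$S_i=\{v\in[\tau]\mid \ex(K'[i,v])>0\}$$
have size at most $\tau^{3/4}$. Let $\Gamma$ be the set of tokens $u$ with $f_i(u)\in S_i$ for all $i$. Then $|\Gamma|<\tau$ by Lemma~\ref{lem_hash}. By prescribing further values, refine $K'$ to a cell $K$ of rank $c-1$ with positive excess.

Assume that $K\cap Y\subseteq X$. Since $\ex(K)>0$, there is a token $u\in K\cap(X\setminus Y)$, and for every $i$ the cell $K[i,f_i(u)]$ has positive excess. Now $K'[i,f_i(u)]$ is a disjoint union of this cell and other cells of rank at most $c$, so it also has positive excess. Hence $f_i(u)\in S_i$ for all $i$, which means $u\in\Gamma$.
\end{proof}

\subsection{The Protocol}

\begin{proof}[Proof of Theorem~\ref{thm_upper}]
First assume that the players hold words in $B^{\bar n}$ with different images under $\alpha$. Either player may start. Let $x$ be the word of the player who speaks in round $d-2$, and let $y$ be the other word.

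{\em Rounds $1,\dots,d-3$.} These are splitting rounds with $T$ parts. There is at least one, because $d\ge4$. Round $d-3$ belongs to the holder of $y$, who additionally sends shifts $s_1,\dots,s_k$ as in Lemma~\ref{lem_samples}(1). Afterwards the holder of $x$ knows a differing interval of length $\bar n/T^{d-3}=\tau T^2$, that is, a differing region. Let $X$ and $Y$ be the two sets of tokens in this region.

{\em Round $d-2$.} The holder of $x$ names the region and sends
\begin{itemize}
\item for each of its pieces, the image of $x$ and the number of tokens of $x$;
\item an index $e$ as in Lemma~\ref{lem_samples}(2), and for each entry of $R_{e+s_1},\dots,R_{e+s_k}$ whether it belongs to $X$;
\item the number $|X\cap K|$ for each cell $K$ of rank at most $c$.
\end{itemize}

{\em Round $d-1$.} The holder of $y$ sends a list of positions together with his letters at these positions. He uses the first of the following cases that applies.
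\begin{enumerate}
\item There is a piece in which $y$ has more tokens than $x$, or a differing piece in which they have equally many. He lists the witnesses of all his tokens in this piece. The list contains a difference by (a) or by Lemma~\ref{lem_aperiodic}, respectively.
\item We have $|X|-|Y|>\Delta$. One of the $k$ samples is accurate for both words, so he sees a token $(I,s)\in X\setminus Y$. He lists $I$, which contains a difference by (b).
\item We have $0<|X|-|Y|\le\Delta$. He computes $K$ and $\Gamma$ as in Lemma~\ref{lem_decode}. He lists $W_y(u)$ for all $u\in K\cap Y$, and $I$ for all $(I,s)\in\Gamma$. The list contains a difference by (a) or (b).
\end{enumerate}
The cases are exhaustive: the region contains a differing piece, so $|X|>|Y|$ whenever the first case does not apply. The list has $O(T)$ positions. In the first case this follows from (\ref{eq_weights}), in the second from $|I|\le T/\tau$, and in the third from Lemma~\ref{lem_hash}(1) and $|\Gamma|\cdot T/\tau\le T$.

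{\em Round $d$.} The holder of $x$ names a listed position where the words differ, and sends his letter.

Every message has $O(T\log T)$ bits. Now let the players hold words of length $n$ over $A$, of which exactly one is in $L$. They group the letters into blocks of length $\ell$ and set aside the remaining fewer than $\ell$ letters. They pad the resulting words over $B$ to length $\bar n$, with $\tau$ as small as possible. Then $T=O(n^{1/(d-1+1/c)})$. They run the protocol above, and send default messages whenever a step is undefined. The letters that were set aside are always added to the list in round $d-1$. If the padded words have different images, the protocol finds a differing block, and hence a differing letter of $A$. Otherwise the words differ in one of the letters that were set aside. The theorem follows from Proposition~\ref{prop_kw}.
\end{proof}

\section{Tight Estimates of the Exponents}\label{sec_exact}

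We first obtain a characterization of quasi-aperiodicity in terms of circuits of a single fixed depth.

\begin{theorem}\label{thm_char}
Let $d\ge4$. A regular language $L$ is quasi-aperiodic if and only if $e_d(L)<1/(d-1)$. The supremum of $e_d(L)$ over the star-free languages $L\subseteq\{a,b\}^*$ is $1/(d-1)$.
\end{theorem}

\begin{proof}
The equivalence follows from Proposition~\ref{prop_classical} and Theorem~\ref{thm_upper}. The supremum is given by Theorem~\ref{thm_dyck}.
\end{proof}

Deciding whether a deterministic finite automaton accepts a quasi-aperiodic language is PSPACE-complete \cite{GSS08}. So for fixed $d\ge4$, the same holds for deciding whether its language has a smaller depth-$d$ exponent than parity.

For the languages $D_k$, our two bounds determine the rate of convergence.

\begin{theorem}\label{thm_exact}
For $d\ge4$ and $k\ge8d+3$,
$$\frac{1}{(16k+40)\,d^2}\;\le\;\frac1{d-1}-e_d(D_k)\;\le\;\frac{4}{k-4d-7}.$$
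\end{theorem}

\begin{proof}
For the right inequality, apply Theorem~\ref{thm_dyck} with $h=\lfloor(k-11)/(4(d-1))\rfloor\ge2$, and note that $h(d-1)\ge(k-4d-7)/4$.

For the left inequality, let $a$ and $b$ act on $\{0,\dots,k\}$ as the partial maps $i\mapsto i+1$ and $i\mapsto i-1$. The generated monoid $M$ recognizes $D_k$. Its elements are restrictions of translations, so $M$ is aperiodic. Moreover, $M$ is closed under taking inverse maps. If $s=us'v$ and the domains of $s$ and $s'$ have the same size, then $s'=u^{-1}sv^{-1}$. Hence the sizes of the domains are strictly monotone along a strict $\le_\gJ$-chain, and the $\gJ$-depth is at most $k+2$. Theorem~\ref{thm_upper} gives $e_d(D_k)\le1/(d-1+1/c)$ with $c=16k+40$. This is at most $1/(d-1)-1/(cd^2)$.
\end{proof}

The upper bound also applies to formulas of fixed depth.

\begin{corollary}\label{cor_constdepth}
For every $k$ there is a $\delta>0$ such that for every fixed $d\ge4$, all formulas of depth $k$ with $n$ leaves have depth-$d$ circuits of size $2^{O(n^{1/(d-1+\delta)})}$. The type of the top gate can be prescribed.
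\end{corollary}

\begin{proof}
By inserting gates of fan-in one, arrange the formula in $2k$ levels of alternating type, with all leaves at the bottom. Write down the values of the leaves from left to right. Between two consecutive leaves insert a letter $\#_j$, where $j$ is the height of their lowest common ancestor. The gates of height $j$ correspond to the maximal factors that contain no $\#_i$ with $i>j$. By induction on $j$, their values are first-order definable. So a single star-free language decides the value of the formula from this word of length $2n-1$. Apply Theorem~\ref{thm_upper} to this language, fix the separators, and substitute the literals for the leaves. Any $\delta<1/c$ absorbs the logarithmic factor. The top gate is determined by the player who starts.
\end{proof}

The hierarchy theorem of \cite{KPPY84} provides monotone formulas of size $n$ and depth $d$, with an AND at the top, whose monotone depth-$d$ circuits with an OR at the top have size $2^{\Omega(n^{1/(d-1)})}$. By Corollary~\ref{cor_constdepth}, negations lower this exponent for every $d\ge4$. The corollary also shows that for $d\geq 4$ the formulas in Theorem~\ref{thm_formulas} cannot have bounded depth.

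\begin{remark}
The condition $d\ge4$ is necessary. By \cite{HJP95} there is a depth-three formula $f$ of linear size whose depth-three circuits with an AND at the top have size $2^{\Omega(\sqrt n)}$. Then $f(x)\wedge\neg f(x')$ is equally hard for both types of top gate. The encoding in the last proof therefore yields a star-free language $L$ with $e_3(L)=1/2$.
\end{remark}

\section{Conclusions}

In the worst case, removing alternations from a star-free language or from a formula costs essentially as much as computing parity. From depth four on, however, every single star-free language is cheaper than parity by a positive amount in the exponent. For the standard witnesses of the dot-depth hierarchy, this amount is inversely proportional to the level.

Two questions remain open. We do not know whether the factor $2^{-O(\sqrt{\log u})}$ in Theorem~\ref{thm_formulas} can be removed. We also do not know the exact value of $e_d(L)$ for a general star-free language $L$. In particular, it would be interesting to know whether this number is always rational, and whether it can be computed from an automaton for $L$.

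\end{document}
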